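\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{{\mathbb G}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\lf}{\mathfrak l}
\newcommand{\m}{\mathfrak m}
\newcommand{\df}{\mathfrak d}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aut}{{\rm Aut}_0}
\newcommand{\id}{{\rm id}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}

\begin{document}

\title{Tame tangents of sub-Riemannian manifolds}
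\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The least dimension of a sub-Riemannian nilpotent Lie group that is not locally quasiconformally equivalent to its tangent cone is five. More generally, we prove that a manifold with constant tangent cone $\G$ is locally quasiconformally equivalent to $\G$ if and only if it is locally contactomorphic to $\G$, provided that the dimension is at most five, or the rank is two, or $\G$ is rigid and satisfies an algebraic condition that we call tameness. In the last case all quasiconformal maps are smooth. This proves the regularity conjecture of Kleiner, M\"uller and Xie for tame groups, which include all Carnot groups of rank two and all free Carnot groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Overture}
\subsection{Overview of the results}
Le Donne, Ottazzi and Warhurst \cite{LOW} found a sub-Riemannian nilpotent Lie group of dimension $16$ that is not locally quasiconformally equivalent to its tangent cone. We ask how small such a group can be, and what exactly the obstruction is. The first question has an elementary answer.

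\begin{theorem}\label{dimension}
Sub-Riemannian nilpotent Lie groups of dimension $n$ that are not locally quasiconformally equivalent to their tangent cones exist if and only if $n\ge5$.
\end{theorem}

Most of the paper concerns the second question. Let $\G$ be a Carnot group. A sub-Riemannian manifold is \emph{of type $\G$} if it is equiregular and all its tangent cones are isomorphic to $\G$. Every sub-Riemannian Lie group has a type. A manifold of type $\G$ is \emph{flat} if it is covered by open sets that admit smooth contact diffeomorphisms onto open subsets of $\G$. The group $\G$ is \emph{rigid} if its local contact vector fields form a finite dimensional space. \emph{Tameness} is a condition on its automorphisms, see Definition~\ref{tame}. Ultrarigid groups, groups of rank two and free Carnot groups are tame.

\begin{theorem}\label{flat}
Let $M$ be a manifold of type $\G$. Assume that $\dim M\le5$, or that the horizontal distribution has rank two, or that $\G$ is rigid and tame. Then $M$ is locally quasiconformally equivalent to $\G$ if and only if $M$ is flat.
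\end{theorem}

For instance, two balls of different radii rolling on each other define a distribution of growth $(2,3,5)$, which is flat exactly when the radii are in ratio $3:1$, see \cite{BM}. For no other ratio is the configuration space locally quasiconformally equivalent to its tangent cone.

In the rigid case we obtain more: the quasiconformal classification is the smooth classification of the distributions.

\begin{theorem}\label{smooth}
Let $\G$ be rigid and tame. Every quasiconformal homeomorphism between manifolds of type $\G$ is a smooth contact diffeomorphism.
\end{theorem}

This is the combination of the next two statements. The first one does not need tameness.

\begin{theorem}\label{criterion}
Let $\G$ be a rigid Carnot group such that every quasiconformal homeomorphism $\G\to\G$ is affine. Then every quasiconformal homeomorphism between manifolds of type $\G$ is a smooth contact diffeomorphism.
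\end{theorem}

\begin{theorem}\label{liouville}
If $\G$ is rigid and tame, then every quasiconformal homeomorphism $\G\to\G$ is affine.
\end{theorem}

We expect Theorem~\ref{flat} to hold for every $\G$, but we do not prove this. For rigid $\G$, what is missing is Theorem~\ref{liouville} without tameness. We treat nonrigid $\G$ only in rank two and in dimension at most five.

\subsection{State of the art}
Pansu \cite{Pan} and Margulis and Mostow \cite{MM} showed that quasiconformal maps preserve almost every tangent cone. The counterexample of \cite{LOW} to the converse has an \emph{ultrarigid} tangent, meaning that its only strata preserving automorphisms are dilations. In the opposite direction, Le Donne and Young \cite{LY} proved that almost all of a manifold of type $\G$ is covered by bi-Lipschitz images of measurable subsets of $\G$.

Kleiner, M\"uller and Xie \cite{KMX1}, following Ottazzi and Warhurst \cite{OW}, conjectured that quasiconformal maps between open subsets of a rigid Carnot group are smooth. To our knowledge, this was known when all strata preserving automorphisms are similarities \cite{CC}, for the rigid Iwasawa groups of ${\rm SL}(n)$ over the real, complex and quaternionic numbers \cite{KMX3}, and for products of such groups \cite{KMX1}. It was open already for the Cartan group, of growth $(2,3,5)$. On any rigid group, contact maps of class $C^2$ \cite{OW} and even $C^1$ \cite{Aus,Lel} are smooth. Theorem~\ref{smooth} proves the conjecture for tame groups and extends it to manifolds.

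Cowling and Ottazzi \cite{CO2} proved that \emph{smooth} global quasiconformal maps of rigid groups are affine. Hence, by Theorem~\ref{criterion}, the conjecture for $\G$ is equivalent to the statement that all global quasiconformal maps of $\G$ are affine. For maps of nonrigid groups we refer to \cite{KMX2}.

We borrow several ideas. Conjugating translations by the unknown map is the method of \cite{LOW}. Weak contact fields appear in \cite{Aus,Lel}, and invariant coset foliations in \cite{Xie,LX}. Pulling back forms by a centre of mass mollification is the method of \cite{KMX1}. We use it to prove a div-curl estimate in the spirit of Murat and Tartar. Our compactness arguments follow the pattern of Campanato and of Evans \cite{Eva}.

\subsection{Structure of the paper}
Section~\ref{notation} collects the background and Section~\ref{sec-tame} defines tame groups. Section~\ref{sec-criterion} proves Theorems~\ref{criterion} and~\ref{dimension}, and deduces Theorem~\ref{flat} from Theorem~\ref{smooth}. Theorem~\ref{liouville} is proved in Sections~\ref{sec-irreducible} and~\ref{sec-reducible}.

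\section{Notation and preliminaries}\label{notation}
\subsection{Carnot groups}
Let $\g=V_1\oplus\dots\oplus V_s$ be the Lie algebra of $\G$, and let $Q=\sum k\dim V_k$. The \emph{rank} is $\dim V_1$. Elements of $\g$ act as left invariant vector fields. We identify $\G$ with $\g$ by the exponential map, write $x^k$ for the component of $x$ in $V_k$, and put $x'=x-x^1$. We denote left translations by $\tau_p$, dilations by $\delta_r$, the distance by $d$, and the $d$-ball of radius $R$ about $0$ by $B_R$. The horizontal distribution is the kernel of $dx'-b(x)\,dx^1$. The component $b_k(x)\colon V_1\to V_k$ of $b(x)$ is a polynomial in $x^1,\dots,x^{k-1}$.

The strata preserving automorphisms form a real algebraic subgroup $\Aut(\g)$ of ${\rm GL}(V_1)$. For $h\in\Aut(\g)$, we write $|h|$ for the operator norm on $V_1$ and $J(h)$ for the determinant on $\g$. The maps $\tau_p\circ h$ are called \emph{affine}. A map $\psi\colon\G\to\G$ is \emph{sublinear} if $d(\psi(x),x)=o(d(0,x))$ as $x\to\infty$. An affine map is sublinear if and only if it is a left translation.

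\subsection{Sub-Riemannian manifolds}\label{charts}
Let $M\subset\R^n$ be a small coordinate domain in a manifold of type $\G$. It has a smooth horizontal frame that identifies every tangent cone with $\G$, see \cite[Section 3]{LY}. Declaring this frame orthonormal is a locally bi-Lipschitz change of metric, which we make.

Compose Bella\"iche's privileged coordinates with the exponential map of the nilpotent approximation, see \cite{Bel,Jea}. This gives bijections $\varphi_x\colon\G\to\R^n$ with $\varphi_x(0)=x$ and the following properties, where $\varphi_{x,r}=\varphi_x\circ\delta_r$.
\begin{itemize}
\item The maps $\varphi_x^{\pm1}$ are polynomials of uniformly bounded degree.
\item As $r\to0$, the pullbacks by $\varphi_{x,r}$ of the distribution and of the distance $d_M/r$ converge to those of $\G$, in $C^\infty_{\rm loc}$ and in $C^0_{\rm loc}$ respectively. The convergence is uniform for $x$ in compact sets.
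\end{itemize}

\subsection{Quasiconformal maps}
We use the following standard facts about a quasiconformal homeomorphism $f$ between manifolds of type $\G$, see \cite{Pan,MM,HK1,HK2}. The map $f$ is locally quasisymmetric, and it is quasisymmetric if it maps $\G$ onto $\G$. Its distributional derivative $Df$ along horizontal directions takes horizontal values, lies in $L^p_{\rm loc}$ for some $p>Q$, and locally satisfies $\int_E|Df|^Q\le C\operatorname{vol}f(E)$. At almost every $x$, the blow-ups of $f$ converge to an isomorphism of tangent cones that extends $Df(x)$.

For $f\colon\G\to\G$, the distortion $|Df|\,|Df^{-1}|$ of the linear maps $Df(x)$ is bounded, and $J(Df)$ has the sign of the degree. If $Df$ is constant, then $f$ is affine. Horizontality reads $Xf'=b(f)Xf^1$ for $X\in V_1$. In terms of $u=f-\id$, it becomes
\begin{equation}\label{contact}
Xu^k=b_k(x)Xu^1+\big(b_k(f)-b_k(x)\big)Xf^1,\qquad k\ge2.
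\end{equation}
By quasisymmetry, the conjugates $f\tau_pf^{-1}$ are sublinear, uniformly for $p$ in compact sets.

\begin{theorem}[{\cite[Corollary 7.2]{CC}, \cite[Theorem 4.1]{CO1}}]\label{conformal}
Let $f$ be a quasiconformal homeomorphism of a nonabelian Carnot group. If $Df$ is almost everywhere a similarity, then $f$ is affine.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{LX}, \cite[Proposition 3.4]{Xie}}]\label{fibres}
Let $f$ be a quasiconformal homeomorphism of $\G$. If $V_1$ is reducible under $\Aut(\g)$, then $f$ is bi-Lipschitz. If $Df$ preserves a subspace $W\subset V_1$ almost everywhere, then $f$ permutes the left cosets of the subgroup generated by $W$.
\end{theorem}

\subsection{Contact vector fields}
A vector field $v$, written in exponential coordinates, is \emph{contact} if it is annihilated by the linearization of \eqref{contact},
\[
(\LL v)(X)=Xv'-b(x)Xv^1-db_x(v)X,\qquad X\in V_1.
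\]
If $V\colon\G\to\g$ represents $v$ in the left invariant frame, this means
\begin{equation}\label{field}
XV+[X,V]\in V_1\qquad\text{for all }X\in V_1.
\end{equation}
So a contact field with $v^1$ constant is right invariant. We say that $v$ has degree $k$ if $\delta_r^*v=r^kv$. Contact fields of degree $0$ come from derivations \cite{Tan}. It follows that a polynomial contact field with $v^1$ affine in $x^1$ generates a flow of affine maps.

\begin{theorem}[{\cite[Theorem 1]{OW}, \cite{DR}}]\label{rankone}
The group $\G$ is nonrigid if and only if $\ad X$ has rank at most one on $\g\otimes\C$ for some nonzero $X\in V_1\otimes\C$.
\end{theorem}

Let $B$ be the Euclidean unit ball of $\g$.

\begin{lemma}\label{finitetype}
Let $\G$ be rigid. Distributional solutions of $\LL v=0$ on $\G$ are polynomials. Moreover, there is $c$ such that for all $N\ge c$
\[
\|v\|_{W^{N-c,\infty}(\frac12B)}\le C_N\big(\|v\|_{L^\infty(B)}+\|\LL v\|_{W^{N,\infty}(B)}\big).
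\]
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the enveloping algebra of $\g$. Let $\mathcal M$ be the quotient of $\mathcal U\otimes\g^*$ by the submodule generated by the equations \eqref{field}. It is graded, with $V_k^*$ in degree $-k$. The pairing $(A,p)\mapsto Ap(0)$ identifies polynomials with the graded dual of $\mathcal U$, and hence polynomial contact fields with the graded dual of $\mathcal M$. Thus $\mathcal M$ is finite dimensional.

Consequently there are $\ell$ and $c$ such that, for each product $A$ of $\ell$ left invariant fields, $AV$ is obtained from $\LL v$ by a differential operator of order at most $c$ with polynomial coefficients. This gives the first claim. The second follows by further differentiation and interpolation.
\end{proof}

\section{Tame groups}\label{sec-tame}

\begin{definition}\label{tame}
A Carnot group is \emph{tame} if each composition factor $W$ of the $\Aut(\g)$-module $V_1$ has one of the following properties:
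\begin{enumerate}
\item $\dim W\le2$;
\item $\Aut(\g)$ acts on $W$ by similarities of some scalar product;
\item the image of $\Aut(\g)$ in ${\rm GL}(W)$ contains ${\rm SL}(W)$.
\end{enumerate}
\end{definition}

\begin{example}
Groups of rank two are tame, and so are the groups for which $\Aut(\g)$ preserves a complete flag of $V_1$. The ultrarigid and the Pansu-rigid groups of \cite{LOW} are tame by (2). Free Carnot groups and their quotients by ${\rm GL}(V_1)$-invariant ideals are tame by (3).
\end{example}

\begin{example}\label{rigidex}
Let $\G$ be nonabelian, of dimension at least $4$. Suppose that $\Aut(\g)\supset{\rm SL}(V_1)$, or that $V_1$ is irreducible of dimension two. If the rank is at least three, then $V_2=\Lambda^2V_1$. If it is two, then $V_3=V_1\otimes V_2$. In both cases $\G$ is rigid by Theorem~\ref{rankone}.
\end{example}

\section{Smoothness and flatness}\label{sec-criterion}
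\subsection{A criterion for smoothness}
We prove Theorem~\ref{criterion}. Let $f\colon M\to\tilde M$ be quasiconformal. We work with $x$ in a compact subset of a coordinate domain and with $r$ small. Put
\[
\tilde r=\tilde r(x,r)=\sup\{d(f(x),f(y)):d(x,y)\le r\},\qquad
f_{x,r}=\tilde\varphi_{f(x),\tilde r}^{-1}\circ f\circ\varphi_{x,r}.
\]
If $r_j\to0$, a subsequence of $f_{x_j,r_j}$ converges locally uniformly to a quasisymmetric homeomorphism $A$ of $\G$ that fixes $0$. By hypothesis $A\in\Aut(\g)$, and $A$ lies in a fixed compact set. Since $A$ commutes with dilations,
\begin{equation}\label{radii}
\tilde r(y_j,tr_j)/\tilde r(x_j,r_j)\to t\qquad\text{if }t>0\text{ and }d(x_j,y_j)=O(r_j).
\end{equation}

In these charts the two distributions are the kernels of $dy'-b_{x,r}(y)dy^1$ and $dy'-\tilde b_{x,r}(y)dy^1$, where $b_{x,r}$ and $\tilde b_{x,r}$ tend to $b$ in $C^\infty_{\rm loc}$. Let $X_i^{x,r}$ be the horizontal fields in the source whose first components are a fixed basis $X_i$ of $V_1$. The \emph{defect} of a map $g$ is
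\[
\df_{x,r}(g)=\big(X_i^{x,r}g'-\tilde b_{x,r}(g)X_i^{x,r}g^1\big)_i.
\]
Thus $\df_{x,r}(f_{x,r})=0$. Fix an integer $D>s$ and let $N=D+c+1$, with $c$ as in Lemma~\ref{finitetype}. Define
\[
e(x,r)=\inf_g\big(\|f_{x,r}-g\|_{C^0(B)}+\|\df_{x,r}(g)\|_{C^N(B)}\big),
\]
where $g$ ranges over polynomial maps of ordinary degree at most $D$ with $|f_{x,r}-g|\le1$ on $B$. Testing with the limits $A$ shows that $e(x,r)\to0$ uniformly as $r\to0$. Choose $R_0$ with $\varphi_{x,r}(B)\subset B(x,R_0r)$, and put
\[
E(x,r)=\sup\{e(y,t):d(x,y)\le R_0r,\ t\le r\}.
\]

\begin{lemma}\label{decay}
There is $C_0$ such that for each $\lambda\in(0,\frac12)$ and all $r\le r_0(\lambda)$,
\[
e(x,\lambda r)\le C_0\lambda^{D+1-s}E(x,r).
\]
\end{lemma}

\begin{proof}
Suppose that the inequality fails for some $\lambda$, along $(x_j,r_j)$ with $r_j\to0$. Define $\eps_j$ by $e(x_j,\lambda r_j)=C_0\lambda^{D+1-s}\eps_j$. Then $E(x_j,r_j)<\eps_j\to0$. We write the index $j$ for $(x_j,r_j)$ and pass to subsequences freely. Constants $C$ do not depend on $\lambda$, $C_0$ or the sequence.

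We have $f_j\to A$. Choose polynomials $g_j$ that witness $e(x_j,r_j)<\eps_j$. Then $g_j\to A$ smoothly. Put $v_j=(f_j-g_j)/\eps_j$, so that $|v_j|\le1$ on $B$.

\emph{Compactness.} Fix $z\in B$ and a small $t>0$. Let $y_j=\varphi_{x_j,r_j}(z)$, and let $h_j$ witness $e(y_j,tr_j)<\eps_j$. The changes of chart $T_j$ and $\tilde T_j$ satisfy $f_j\circ T_j=\tilde T_j\circ f_{y_j,tr_j}$. They and their inverses are polynomials of bounded degree. For large $j$, the set $T_j(B)$ contains a fixed neighbourhood $O$ of $z$. By \eqref{radii}, $\tilde T_j$ sends a fixed Euclidean ball containing $h_j(B)$ and $f_{y_j,tr_j}(B)$ to a set of diameter at most $Ct$. Hence it is $Ct$-Lipschitz on that ball, and
\[
|f_j-\tilde T_j\circ h_j\circ T_j^{-1}|\le Ct\eps_j\quad\text{on }O.
\]
So on $O$ the functions $v_j$ are within $Ct$ of a bounded sequence of polynomials of bounded degree. As $z$ and $t$ are arbitrary, the $v_j$ are equicontinuous. We may assume that $v_j\to v$ locally uniformly in $B$.

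\emph{The limit equation.} We may also assume that $\df_j(g_j)/\eps_j\to w$ in $C^{N-1}$, with $\|w\|_{W^{N,\infty}}\le C$. Subtracting $\df_j(g_j)$ from $\df_j(f_j)=0$ gives
\[
X_i^jv_j'-\tilde b_j(g_j)X_i^jv_j^1-\frac{\tilde b_j(f_j)-\tilde b_j(g_j)}{\eps_j}\,X_i^jf_j^1=-\frac{\df_j(g_j)_i}{\eps_j}.
\]
The fraction on the left tends locally uniformly to $db_{Ay}(v)$. The functions $X_i^jf_j^1$ are bounded in $L^Q$, so they tend weakly to $AX_i$. Since $b(Ay)A=Ab(y)$, we obtain $A\LL(A^{-1}v)=-w$. By Lemma~\ref{finitetype}, $\|v\|_{W^{D+1,\infty}(\frac12B)}\le C$.

\emph{Improvement.} Let $p$ be the Taylor polynomial of $v$ of degree $D$ at $0$, and let $\hat g_j=g_j+\eps_jp$. The functions $q_j=\df_j(\hat g_j)/\eps_j$ have $C^N$ norm at most $C$. They converge in $C^{N-1}$ to $A\LL(A^{-1}(p-v))$, whose derivatives of order less than $D$ vanish at $0$. Therefore, for large $j$,
\[
\|q_j\circ\delta_\lambda\|_{C^N(B)}\le C\lambda^D,\qquad
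\|(f_j-\hat g_j)\circ\delta_\lambda\|_{C^0(B)}\le C\lambda^{D+1}\eps_j.
\]
By \eqref{radii}, $f_{x_j,\lambda r_j}=\delta_{1/\lambda_j}f_j\delta_\lambda$ with $\lambda_j\to\lambda$. In the corresponding charts, the polynomial $\delta_{1/\lambda_j}\hat g_j\delta_\lambda$ has defect $\lambda\eps_j\delta_{1/\lambda_j}q_j\circ\delta_\lambda$. Thus $e(x_j,\lambda r_j)\le C\lambda^{D+1-s}\eps_j$. This is a contradiction if $C_0>C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Fix $\lambda$ with $C_0\lambda\le1$, a point $x_0$, and a small $r_0$. Let $\eta_k$ be the supremum of $e(y,t)$ over $t\le\lambda^kr_0$ and $d(x_0,y)\le r_0+2R_0\lambda^kr_0$. Lemma~\ref{decay} gives $\eta_{k+1}\le\lambda^{D-s}\eta_k$. Hence $e(x,r)\le Cr^{D-s}$ for $x$ near $x_0$.

Return to the original coordinates. The set $\varphi_{x,r}(B)$ contains a Euclidean ball of radius $r^s/C$ about $x$. On it, $f$ is within $Cr^{D-s}$ of a polynomial whose degree is bounded independently of $x$ and $r$. So the finite differences of $f$ of a fixed high order and of step $h$ are $O(|h|^{(D-s)/s})$. By the characterization of H\"older--Zygmund spaces by differences, $f\in C^k$ for $k<(D-s)/s$. Since $D$ is arbitrary, $f$ is smooth, and so is $f^{-1}$. It is contact because $Df$ is horizontal.
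\end{proof}

\subsection{A counterexample of least dimension}\label{example}
\begin{proof}[Proof of Theorem~\ref{dimension}]
Let $n\ge5$. Let $\mathfrak h$ have basis $e_1,\dots,e_n$ and nonzero brackets
\[
[e_1,e_2]=e_3,\qquad[e_1,e_3]=e_4,\qquad[e_2,e_3]=e_5.
\]
On the nilpotent group $H=\exp\mathfrak h$, take the horizontal distribution spanned by all $e_i$ except $e_4$ and $e_5$. The tangent cone $\G$ has the same brackets, except that $[e_1,e_2]=0$. The hyperplane $\Pi=\operatorname{span}(e_1,e_2,e_6,\dots,e_n)$ of $V_1$ is the set of $X\in V_1$ for which $\ad X$ has rank at most one on $\g$. It is therefore invariant under $\Aut(\g)$.

Let $f$ be a quasiconformal map from an open subset of $H$ to $\G$, and let $u$ be the $e_3$-coordinate of $f$. Then $Xu=0$ for $X\in\Pi$, in the sense of distributions. But $\Pi$ generates $\mathfrak h$, so $u$ is locally constant. This is impossible, since $f$ is open.

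In dimension at most four, a manifold of type $\G$ either has corank at most one, with Levi form of constant rank, or has growth $(2,3,4)$. It is flat by the theorems of Darboux and Engel. Contact diffeomorphisms are locally bi-Lipschitz, so there is no example.
\end{proof}

\subsection{Proof of Theorem~\ref{flat}}
We have to show that local quasiconformal equivalence implies flatness. For rigid tame $\G$, this is Theorem~\ref{smooth}.

\emph{Rank two.} It remains to treat nonrigid $\G$ of dimension $n\ge5$. Let $Y$ be given by Theorem~\ref{rankone}. As $[Y,V_1]\ne0$, we have $[Y,[\g,\g]]=0$. In particular $Y$ spans the complexified kernel of $V_1\to{\rm Hom}(V_2,V_3)$, so we may take it real. Complete it to a basis $X,Y$ of $V_1$. The vectors $(\ad X)^jY$ then commute, by the Jacobi identity. So $\G$ is the model filiform group $\F_n$, the space of $(n-2)$-jets of functions of one variable.

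Write $\HH^i$ for the span of brackets of length at most $i$ of a distribution $\HH$. By the Goursat normal form theorem \cite{Mur}, a rank two distribution is locally that of $\F_n$ if
\begin{equation}\label{goursat}
\operatorname{rank}\HH^i=i+1\quad\text{and}\quad[\HH^i,\HH^i]\subset\HH^{i+1}\qquad(1\le i<n).
\end{equation}
So the next lemma settles this case.

\begin{lemma}
Let $\HH$ be an equiregular distribution of rank two on an $n$-manifold $M$, and let $p$ exceed the homogeneous dimension of $\F_n$. Let $f\colon M\to\F_n$ be continuous, with $Df\in L^p_{\rm loc}$ horizontal and invertible almost everywhere. Then \eqref{goursat} holds.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n\le4$ being automatic. The exponent $p$ also exceeds the homogeneous dimension of $M$. So $f$ blows up to a homomorphism at almost every point, see \cite[Appendix A]{KMX1}. This homomorphism is onto, hence an isomorphism. This gives the ranks in \eqref{goursat}.

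Let $\ell\subset\HH$ be the line field with $[\ell,\HH^2]\subset\HH^2$, and let $\pi\colon M\to M_1$ be its local leaf space. Then $\HH^2$ is the preimage of a bracket generating rank two distribution $\HH_1$ on $M_1$. Since $\HH+[\ell,\HH]=\HH^2$, there are coordinates $(x,y)\in M_1\times\R$ and a frame $X_0,X_1$ of $\HH_1$ such that $\HH$ is spanned by $\partial_y$ and $X_0+yX_1$.

The differential of $f$ maps $\ell$ to the fibres of the jet projection ${\rm pr}\colon\F_n\to\F_{n-1}$. Hence ${\rm pr}\circ f=f_1\circ\pi$ for a continuous map $f_1$. By Fubini's theorem, $X_0f_1$ and $X_1f_1$ are horizontal and in $L^p_{\rm loc}$. A point of $\F_n$ is determined by its projection together with the projection of its horizontal plane. Thus $f(x,y)$ is almost everywhere determined by $f_1(x)$ and the line through $(X_0f_1+yX_1f_1)(x)$. As $\partial_yf\ne0$, the derivative $Df_1$ is invertible almost everywhere.

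By induction, \eqref{goursat} holds for $\HH_1$ on the dense open set where it is equiregular. Since $\HH^{i+1}$ is the preimage of $\HH_1^i$, the inclusions in \eqref{goursat} hold on a dense subset of $M$, and hence everywhere.
\end{proof}

\emph{Dimension at most five.} After Darboux's theorem and the rank two case, only the growth vectors $(3,4,5)$ and $(3,5)$ are left. In the first case $\HH$ has a Cauchy characteristic line, and the local quotient is an Engel manifold. So all such manifolds are flat.

In the second case, the kernel of the bracket $\Lambda^2\HH\to TM/\HH$ is $\Lambda^2\Pi$ for a plane field $\Pi$. Isomorphisms of tangent cones preserve $\Pi$. If $\Pi$ is not integrable, it is bracket generating on an open set, and the argument of Section~\ref{example} excludes quasiconformal charts there. If $\Pi$ is integrable, let $\pi\colon M\to M_1$ be its local leaf space. Then $x\mapsto d\pi(\HH_x)$ is a local diffeomorphism onto the projectivized tangent bundle of the $3$-manifold $M_1$. It carries $\HH$ to the tautological distribution. The same applies to $\G$, so $M$ is flat. \qed

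\section{Groups with irreducible first stratum}\label{sec-irreducible}
The aim of this section is the following case of Theorem~\ref{liouville}.

\begin{proposition}\label{irreducible}
If $\G$ is as in Example~\ref{rigidex}, then every quasiconformal homeomorphism of $\G$ is affine.
\end{proposition}

\subsection{Null Lagrangians}
For now $\G$ is any Carnot group. Let $\rho$ be the representation of $\Aut(\g)$ on the real homology $H_*(\g)$. A class or a form has \emph{weight} $w$ if $\delta_r$ multiplies it by $r^w$. For an endomorphism $T$ of $H_*(\g)$ that preserves degree and weight, put
\[
\Lambda_T(h)=\tr\Big(T\,\big(\rho(h)-1\big)\big(J(h)\rho(h)^{-1}-1\big)\Big).
\]
By Poincar\'e duality, $\Lambda_T(h)\operatorname{vol}$ is a finite sum of terms
\begin{equation}\label{product}
(h^*\omega-\omega)\wedge(h^*\beta-\beta).
\end{equation}
Here $\omega$ and $\beta$ are closed left invariant forms of complementary degrees and of weights $w$ and $Q-w$, with $0<w<Q$. Indeed, for $T=\omega(\cdot)z$, where $z$ is a cycle, take $\beta=\pm i_z\operatorname{vol}$.

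Let $\Phi(t)=t^2+t^Q$ and
\[
\KK_\kappa=\{h\in\Aut(\g):J(h)>0,\ |h|\,|h^{-1}|\le\kappa\}.
\]
We call $\G$ \emph{coercive} if for each $\kappa$ there is $T$ such that $\Lambda_T(h)\ge\Phi(|h-I|)$ on $\KK_\kappa$.

The \emph{centre of mass} of a compactly supported probability measure $\mu$ on $\G$ is the point $z$ with $\int z^{-1}y\,d\mu(y)=0$, see \cite{BK,KMX1}. Solving this equation stratum by stratum shows that $z$ is unique and is a polynomial in finitely many moments of $\mu$. It is equivariant under affine maps.

In particular, after a left translation a map $f$ satisfies $\int_{B_1}f=0$. Suppose also that $f$ satisfies \eqref{contact} and that $|f|\le L$ on $B_R$, where $R\ge1$. Then $|Xu^k|\le C(|Df-I|+\sum_{j<k}|u^j|)$ for $u=f-\id$. The Poincar\'e inequality and induction on $k$ give
\begin{equation}\label{poincare}
\|u\|_{L^1(B_R)}+\sum_i\|X_iu\|_{L^1(B_R)}\le C(R,L)\,\|Df-I\|_{L^1(B_R)}.
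\end{equation}

\begin{lemma}\label{caccioppoli}
Let $\G$ be coercive. Let $f\colon\G\to\G$ be $\eta$-quasisymmetric and orientation preserving, with $|f|\le L$ on $B_3$. For $0<\eps<1$,
\[
\int_{B_1}\Phi(|Df-I|)\le C\eps\int_{B_3}\Phi(|Df-I|)+C_\eps\|f-\id\|_{L^1(B_3)}^2,
\]
where $C$ depends only on $\G$, $\eta$, $L$, and $C_\eps$ also on $\eps$.
\end{lemma}

\begin{proof}
Fix a smooth even probability density $\sigma$ supported in $B_1$. Let $F(x,t)$ be the centre of mass of the image of $\sigma$ under $y\mapsto f(x\delta_ty)$. The map $F$ is smooth on $\G\times(0,\infty)$. If $f$ is affine, then $F(x,t)=f(x)$. Give $\G\times(0,\infty)$ a Riemannian metric invariant under the maps $(y,r)\mapsto(x\delta_ty,tr)$, with volume $t^{-Q-1}dx\,dt$. We regard forms on $\G$ as forms on this product.

Let $a(x,t)=\avg_{B(x,t)}|Df-I|$. We claim that a left invariant form $\omega$ of weight $w\ge1$ satisfies
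\begin{equation}\label{form}
|F^*\omega-\omega|\le Ct^w(a+a^w).
\end{equation}
By equivariance, we may take $(x,t)=(0,1)$ and $\int_{B_1}f=0$. Quasisymmetry and the Poincar\'e inequality for $d(f(\cdot),f(0))$ give $\operatorname{diam}f(B_1)\le C(1+a)$. The $1$-jet of $F$ at $(0,1)$ is a polynomial in finitely many integrals over $B_1$ of polynomials in $f$ against fixed smooth functions. If $a\ge1$, then $\delta_{1/a}f$ is bounded on $B_1$, so $|F^*\omega|\le Ca^w$. If $a\le1$, then $f$ is bounded on $B_1$, so $|F^*\omega-\omega|\le C\|f-\id\|_{L^1(B_1)}\le Ca$ by \eqref{poincare}. This proves \eqref{form}.

For a term \eqref{product}, the form $\Theta=(F^*\omega-\omega)\wedge(F^*\beta-\beta)$ is closed, and $|\Theta|\le Ct^Q\Phi(a)$. Take $0\le\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$. For $t\le1$ we have $|d\chi|\le Ct$. For $0<t<\eps$, Stokes' theorem and Jensen's inequality give
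\[
\Big|\int_{\G\times\{t\}}\chi\Theta-\int_{\G\times\{\eps\}}\chi\Theta\Big|
\le C\int_0^\eps\!\!\int_{B_2}\Phi(a(x,r))\,dx\,dr\le C\eps\int_{B_3}\Phi(|Df-I|).
\]
On $B_2\times\{\eps\}$, both factors of $\Theta$ are bounded by $C_\eps\|f-\id\|_{L^1(B_3)}$.

Now let $t\to0$. The weights add up to $Q$. So at each point of Pansu differentiability, the restriction of $\Theta$ to $\G\times\{t\}$ tends to \eqref{product} with $h=Df(x)$. It is dominated by $C\avg_{B(x,t)}\Phi(|Df-I|)$, which converges in $L^1(B_2)$. Hence the integrals converge. Summing over the terms of $\Lambda_T$ bounds $\int\chi\Lambda_T(Df)$ by the asserted right hand side. Coercivity finishes the proof.
\end{proof}

\begin{proposition}\label{coercive}
If $\G$ is rigid and coercive, then every quasiconformal homeomorphism $f$ of $\G$ is affine.
\end{proposition}

\begin{proof}
It suffices to show that every sublinear quasiconformal map $\psi$ is affine. Indeed, each $f\tau_pf^{-1}$ is then a translation. So $f$ is a translate of an automorphism, which preserves $V_1$ by horizontality.

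The maps $\psi_R=\delta_{1/R}\psi\delta_R$ tend to the identity as $R\to\infty$. Thus they preserve orientation, and $\int_{B_3}\Phi(|D\psi_R-I|)$ stays bounded. By Lemma~\ref{caccioppoli}, the finite number $\limsup_R\avg_{B_R}\Phi(|D\psi-I|)$ is at most $C\eps$ times itself, so it is zero. Put
\[
e(R)^2=\min\big\{\avg_{B_R}\Phi(|D\psi-h|):h\in\Aut(\g),\ |h-I|\le\tfrac12\big\},
\]
and let $h_R$ be a minimizer. Then $e(R)\to0$ and $h_R\to I$.

If $\psi$ is not affine, there are $R_j\to\infty$ such that $e_j=e(R_j)>0$ and $e(R)\le e_j$ for $R\ge R_j$. Let $f_j$ be $h_{R_j}^{-1}\psi_{R_j}$, translated so that $\int_{B_1}f_j=0$. Then $f_j\to\id$ locally uniformly. Comparing minimizers at consecutive dyadic scales gives
\[
\int_{B_3}\Phi(|Df_j-I|)\le Ce_j^2,\qquad\avg_{B_R}|Df_j-I|\le Ce_j\log(2R)\quad(R\ge1).
\]
By \eqref{poincare} and Rellich's theorem, a subsequence of $(f_j-\id)/e_j$ converges in $L^1_{\rm loc}$ to some $v$. The nonlinear part of \eqref{contact} is $O(|u|^2+|u|\,|Df_j-I|)$, which is $o(e_j)$ in $L^1_{\rm loc}$. So $\LL v=0$, and $v$ is a polynomial by Lemma~\ref{finitetype}. The averages of $|X_iv^1|$ grow at most logarithmically, so $X_iv^1$ is constant. Hence the flow $\phi_t$ of $v$ is affine.

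The maps $g_j=\phi_{-e_j}\circ f_j$ satisfy $\int_{B_3}\Phi(|Dg_j-I|)\le Ce_j^2$ and $\|g_j-\id\|_{L^1(B_3)}=o(e_j)$. By Lemma~\ref{caccioppoli}, $\int_{B_1}\Phi(|Dg_j-I|)=o(e_j^2)$. Now $Dg_j$ is $D\psi_{R_j}$ multiplied by a constant automorphism that tends to $I$. So $e(R_j)=o(e_j)$, a contradiction.
\end{proof}

\subsection{Homology classes of even weight}
Let $\G$ be as in Example~\ref{rigidex}, of rank $m$. The group $\Aut(\g)$ is algebraic, irreducible, and contains the scalars. If $m=2$, its Lie algebra is reductive, so it is scalar, conformal, diagonal or $\mathfrak{gl}_2$. In the first two cases $\Aut(\g)$ consists of similarities, and Theorem~\ref{conformal} proves Proposition~\ref{irreducible}. Two cases remain:
\begin{itemize}
\item the \emph{linear case}, in which $\Aut(\g)={\rm GL}(V_1)$;
\item the \emph{monomial case}, in which $m=2$ and $\Aut(\g)$ consists of all invertible diagonal and antidiagonal matrices.
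\end{itemize}
Let $\m$ be the subalgebra generated by the first two basis vectors $X$ and $Y$. It is bigraded, and exchanging $X$ and $Y$ gives an automorphism $\varsigma$ of $\m$. The space $H_*(\m)$ is the sum of those weight spaces of the diagonal group in $H_*(\g)$ that involve only $X$ and $Y$.

\begin{lemma}\label{classes}
In the linear case, $H_*(\g)$ contains an irreducible module of highest weight $(2a,2b,0,\dots,0)$, where $a\ge b\ge1$, and $a>b$ if $m=2$.

In the monomial case, there are nonzero classes of bidegrees $(a,b)$ and $(c,c)$, with $a\ne b$ and $0<2c<Q$, such that either $a,b$ are even, or $a,b$ and one of $c,Q/2$ are odd.
\end{lemma}

\begin{proof}
We use the Euler characteristic
\[
P(x,y)=\prod_{a,b}(1-x^ay^b)^{\dim\m_{a,b}}=\sum_{i,a,b}(-1)^i\dim H_i(\m)_{a,b}\,x^ay^b.
\]
First we find a class of bidegree $(c,c)$ in the monomial case. The algebra $\m$ is free up to degree three. If $\m_{2,2}=0$, there is a minimal relation of bidegree $(2,2)$, that is, a class in $H_2$. Otherwise the diagonal part of $P$ is divisible by $(1-xy)(1-x^2y^2)$. It then has a double root at $xy=1$, so it differs from $1\pm(xy)^{Q/2}$.

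Now put $Y_j=(\ad X)^jY$, and let $r\ge1$ be maximal with $Y_r\ne0$. If $m=2$, then $r\ge2$.

\emph{Suppose $[Y_{r-1},Y_r]=0$.} Then $X\wedge Y_{r-1}\wedge Y_r$ is a cycle of bidegree $(2r,2)$. Let $\xi$ and $\eta_j$ be the bihomogeneous forms dual to $X$ and $Y_j$. We have $d\xi=d\eta_0=0$ and $d\eta_j=-\xi\wedge\eta_{j-1}$. So $\xi\wedge\eta_{r-1}\wedge\eta_r$ is closed, and the cycle is not a boundary. In the linear case it is killed by the derivation $Y\mapsto X$, so it is a highest weight vector. This proves the lemma.

\emph{Suppose $[Y_{r-1},Y_r]\ne0$ and $r\ge3$.} Since $[X,[Y_{r-2},Y_r]]=[Y_{r-1},Y_r]$, we have $\m_{2r-2,2}\ne0$. By symmetry, $P=(1-x^2y^{2r-2})P_1$ with $P_1(0,0)=1$. Multiplication by the first factor preserves the parities of the exponents of a monomial $x^py^q$. In each parity class, it raises the largest occurring value of $q-p$ by $2r-4\ge2$.

Hence $P$ contains a monomial with $p,q$ even and $q>p$, which settles the monomial case. Likewise $(x-y)P_1$ contains $y$, so $(x-y)P$ contains a monomial with $p$ even, $q$ odd and $q-p\ge3$. In the linear case, Weyl's character formula for ${\rm GL}_2$ shows that the highest weight $(q-1,p)$ occurs. Here $p\ne0$, because there are no chains of bidegree $(q-1,0)$.

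\emph{Suppose $[Y_{r-1},Y_r]\ne0$ and $r\le2$.} If $r=1$, then $\m$ has step two by symmetry, so $r=2$. In the linear case, the degree four part of the free Lie algebra on $X,Y$ is irreducible, so $Y_3=0$ would force $[Y_1,Y_2]=0$. We are thus in the monomial case, and $X\wedge Y_2$ is a nonzero class of bidegree $(3,1)$, detected by $\xi\wedge\eta_2$.

The relations $(\ad X)^3Y=(\ad Y)^3X=0$ present the positive part of affine $\mathfrak{sl}_2$, see \cite[Theorem 9.11]{Kac}. Its homogeneous components are lines, of bidegrees $(k,k-1)$, $(k-1,k)$ and $(k,k)$ with $k\ge1$. If $\m_{4,3}\ne0$, then the product of the lines $\m_{k,k-1}$ with $k\le4$ spans all chains of bidegree $(10,6)$, and gives an even class. Otherwise $\m$ is the truncation of that algebra at step six or five. At step six, $Q/2=15$. At step five, there is a minimal relation of bidegree $(3,3)$, and we take $c=3$.
\end{proof}

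\subsection{Proof of Proposition~\ref{irreducible}}
By Proposition~\ref{coercive}, it suffices to prove coercivity. Fix $\kappa$. On $\KK_\kappa$ we have $J(h)\asymp|h|^Q$. In weight $w$, we have $\rho(h)=O(|h|^w)$ and $J(h)\rho(h)^{-1}=O(|h|^{Q-w})$. The identity of $H_1(\g)=V_1$ gives
\[
\Lambda_1(h)=m(J+1)-\tr h-J\tr h^{-1}.
\]

\emph{The linear case.} Let $E$ be the module of Lemma~\ref{classes}. The group ${\rm SL}(V_1)$ acts nontrivially on it. Give $E$ a scalar product with $\rho(h^{t})=\rho(h)^{t}$, and let $u$ be a unit highest weight vector. Then
\[
\langle\rho(h)u,u\rangle=\Delta_1(h)^{2a-2b}\Delta_2(h)^{2b}\ge0,
\]
where the $\Delta_i$ are the leading principal minors. So the average of $u$ over ${\rm O}(V_1)$ is nonzero. Let $v$ be this average, normalized to unit length. Let $\Lambda_2$ correspond to $T=I_E/\dim E-\langle\cdot,v\rangle v$, extended by zero on an invariant complement of $E$.

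Write $h=\exp(\alpha I+S+\Omega)$, with $S$ symmetric and traceless and $\Omega$ skew. Let $\dot S$ and $\dot\Omega$ be their actions on $E$. We have $\tr T=\tr T\dot S=\tr T\dot\Omega=0$. In Hilbert--Schmidt norms, the quadratic parts of $\Lambda_1$ and $\Lambda_2$ at $I$ are therefore
\[
m(Q-1)\alpha^2-\|S\|^2+\|\Omega\|^2\qquad\text{and}\qquad
\Big(|\dot Sv|^2-\frac{\|\dot S\|^2}{\dim E}\Big)+\frac{\|\dot\Omega\|^2}{\dim E}.
\]
The expression in parentheses is ${\rm O}(V_1)$-invariant, so it is a multiple of $\|S\|^2$. Take orthonormal bases $S_i$ and $\Omega_j$. The Casimir operator $\sum\dot S_i^2-\sum\dot\Omega_j^2$ is scalar on $E$. Comparing its value on $v$ with its trace gives
\[
\sum|\dot S_iv|^2=\Big(\sum\|\dot S_i\|^2+\sum\|\dot\Omega_j\|^2\Big)\Big/\dim E.
\]
So the multiple is positive. For small $\eps>0$, the function $\Lambda=\Lambda_2+\eps\Lambda_1$ thus has a positive definite Hessian at $I$.

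On scalars $tI\in\KK_\kappa$ we have $\Lambda=\eps m(t-1)(t^{Q-1}-1)$, which is positive for $t\ne1$. As $|h|$ tends to $0$ or to $\infty$, we have $\Lambda_1\asymp1+|h|^Q$ and $\Lambda_2=o(1+|h|^Q)$. Hence $\Lambda\ge\Phi(|h-I|)/C$ outside a compact set $\mathcal C\subset\KK_\kappa$ that contains no scalar.

Let $h_0\in\mathcal C$. There are $u_1,u_2$ in the ${\rm O}(V_1)$-orbit of $u$ with
\[
\langle u_1,u_2\rangle=0<\langle\rho(h_0)u_1,u_2\rangle.
\]
Indeed, if $m=2$, use a line moved by $h_0$ and its orthogonal line. If $m\ge3$, take a plane $\Pi_1$ moved by $h_0$, and a plane $\Pi_2$ whose pairing with $\Pi_1$ is degenerate while its pairing with $h_0\Pi_1$ is not. Then use generic lines in these planes. For $T=-\langle\cdot,u_2\rangle u_1$ we get
\[
\Lambda_T(h)=\langle\rho(h)u_1,u_2\rangle+J(h)\langle\rho(h)^{-1}u_1,u_2\rangle.
\]
This is nonnegative on $\KK_\kappa$ and positive at $h_0$. Adding large multiples of finitely many such functions to $\Lambda$ proves coercivity.

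\emph{The monomial case.} Write $h={\rm diag}(\lambda,\mu)$ or $h={\rm diag}(\lambda,\mu)\varsigma$, with $|\lambda|=te^q$ and $|\mu|=te^{-q}$. On $\KK_\kappa$, the number $q$ is bounded and $J=t^Q$. For $0<w<Q$, put
\[
p_w(t)=(t^w-1)(t^{Q-w}-1)\asymp\Phi(|t-1|).
\]
Choose the class of bidegree $(c,c)$ to be an eigenvector of $\varsigma$. The group acts on it by a character $\chi=\pm t^{2c}$. This gives $\Lambda_0=(\chi-1)(J/\chi-1)$. It equals $p_{2c}(t)$ on $\KK^+=\KK_\kappa\cap\{\chi>0\}$, and it is at least $1+t^Q$ on the rest of $\KK_\kappa$. By the parity conditions, $\lambda^a\mu^b$ is positive on the diagonal part of $\KK^+$ and has constant sign on the antidiagonal part.

Let $\pi$ be a projection onto the line of the class of bidegree $(a,b)$ that respects the gradings. Put $w=a+b$. On the diagonal part of $\KK^+$, the choice $T=-\pi-\varsigma\pi\varsigma$ gives
\[
\Lambda_2=-2p_w(t)+2(t^w+t^{Q-w})\big(\cosh((a-b)q)-1\big).
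\]
For large $C$, the sum $C\Lambda_0+\Lambda_2$ is there at least a positive multiple of $\Phi(|t-1|)+q^2$. The function $\Lambda_1$ is $O(\Phi(|h-I|))$, and it is positive at the matrices ${\rm diag}(\pm1,\pm1)\ne I$ of $\KK^+$. So for small $\eps$, the function $\Lambda=C\Lambda_0+\Lambda_2+\eps\Lambda_1$ is at least a positive multiple of $\Phi(|h-I|)$ on the diagonal part of $\KK^+$.

The choice $T=\mp\varsigma\pi$ gives a function $\Lambda_3$ that vanishes on diagonal matrices. On antidiagonal matrices it equals $\pm(\lambda^a\mu^b+J\mu^{-a}\lambda^{-b})$. We take the sign that makes it positive on the antidiagonal part of $\KK^+$. Adding a large multiple of $\Lambda_3$ to $\Lambda$ gives positivity on the compact piece of that part where $\frac12\le t\le2$. On the portion of $\KK_\kappa$ not yet covered, $\Lambda_0\asymp1+t^Q$. So adding a large multiple of $\Lambda_0$ proves coercivity. \qed

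\section{Groups with reducible first stratum}\label{sec-reducible}
Let $\G$ be rigid and tame. By Theorem~\ref{rankone}, it is nonabelian and has dimension at least four. If $V_1$ is irreducible, Theorem~\ref{liouville} follows from Theorem~\ref{conformal} and Proposition~\ref{irreducible}. We assume from now on that $V_1$ is reducible. By Theorem~\ref{fibres}, the group $\Gamma$ of quasiconformal homeomorphisms of $\G$ consists of bi-Lipschitz maps.

\subsection{The translations normalized by all maps}
Let $L$ be the set of $p\in\G$ such that $f\tau_pf^{-1}$ is a left translation for all $f\in\Gamma$. It is a closed subgroup, and it is normal in $\Gamma$. So it is connected, and its Lie algebra $\lf$ is a graded $\Aut(\g)$-invariant ideal. Each $f\in\Gamma$ induces a bi-Lipschitz map $\bar f$ of the Carnot group $\bar\G=\G/L$.

There is an automorphism $\alpha$ of $L$ with $f(px)=\alpha(p)f(x)$ for $p\in L$. Thus $f(xq)=f(x)\alpha_x(q)$ for $q\in L$, where $\alpha_x={\rm Ad}_{f(x)}^{-1}\circ\alpha\circ{\rm Ad}_x$. The automorphism $\alpha_x$ is bi-Lipschitz for $d$, so it preserves the grading. Inner automorphisms act trivially on the associated graded space. So $\alpha_x$ does not depend on $x$, and
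\begin{equation}\label{core}
Df|_{\lf}\text{ is constant},\qquad f(xq)=f(x)\,Df(q)\quad(q\in L).
\end{equation}
It therefore suffices to prove that $L=\G$.

\begin{lemma}\label{lift}
If $f\in\Gamma$ and $\bar f$ is affine, then $f$ is affine.
\end{lemma}

\begin{proof}
After composing with an affine map, we may assume that $f(0)=0$, $\bar f=\id$ and $Df|_\lf=\id$. Then $f(x)=x\exp V(x)$ with $V(x)\in\lf$, and $\alpha=\alpha_0=\id$. So $f$ commutes with both left and right translations by $L$. Hence $V$ takes values in the centre of $\lf$, an abelian ideal of $\g$. The horizontality of $f$ then reads $X+[X,V]+XV\in V_1$, which is \eqref{field}. By Lemma~\ref{finitetype}, $f$ is a polynomial. Since $Df$ is bounded, it is constant.
\end{proof}

\begin{lemma}\label{flow}
The first stratum $\bar V_1$ of $\bar\g$ contains no nonzero central element.
\end{lemma}

\begin{proof}
Let $Y\in V_1$ be central modulo $\lf$, and let $f\in\Gamma$. Put $\psi_t=f\tau_{\exp tY}f^{-1}$ and $u_t=\psi_t-\id$. The maps $\psi_t$ are uniformly Lipschitz, and $D\psi_t\to I$ in $L^1_{\rm loc}$ as $t\to0$. We have $\exp(tY)x=x\exp(tY)q$ with $q\in L\cap[\G,\G]$. So \eqref{core} gives $u_t^1=O(t)$.

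Assume that $u_t^j=O(t)$ locally uniformly for $j<k$. By \eqref{contact}, the horizontal derivatives of $u_t^k-b_k(x)u_t^1$ are $O(t)$. So $u_t^k=c_t+O(t)$ locally uniformly, with $c_t$ constant. For $n=\lfloor1/t\rfloor$, the bounded quantity $u^k_{nt}(0)=\sum_{i<n}u_t^k(\psi_{it}(0))$ equals $nc_t+O(1)$. Thus $c_t=O(t)$. By induction, $u_t=O(t)$ locally uniformly.

Let $v$ be a weak* limit of $u_t/t$ in $L^\infty_{\rm loc}$, along a sequence $t\downarrow0$. Since $D\psi_t$ converges strongly, \eqref{contact} gives $\LL v=0$. So $v$ is a polynomial. Moreover $(f(\exp(tY)x)-f(x))/t=u_t(f(x))/t$ tends weakly to $v(f(x))$. As $v\circ f$ is continuous, $\psi_t$ is the flow of $v$.

Suppose that the top homogeneous part $v_k\ne0$ of $v$ has degree $k\ge0$. As $R\to\infty$, the maps $\delta_{1/R}\psi_{tR^{-k}}\delta_R$ converge, for small $t$, to the local flow of $v_k$. By sublinearity they also converge to the identity, which is absurd. So all parts of $v$ have negative degree, $v^1$ is constant, and $\psi_t$ is a left translation. Hence $Y\in\lf$.
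\end{proof}

\begin{lemma}\label{ideal}
If $u$ is a Lipschitz function on a Carnot group, then the left invariant fields $Y$ with $Yu=0$ form an ideal.
\end{lemma}

\begin{proof}
Let $Yu=0$ and let $X$ be horizontal. Then $Y^kXu=((\ad Y)^kX)u$, which vanishes for large $k$. So the bounded function $Xu$ is polynomial, hence constant, along almost every integral curve of $Y$. Thus $[Y,X]u=YXu=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{liouville}}
Suppose that $L\ne\G$. Let $W\subset\bar V_1$ be a minimal nonzero $\Aut(\g)$-invariant subspace. It generates a subalgebra $\kk$ and a subgroup $K$ of $\bar\G$. By Theorem~\ref{fibres}, each $\bar f$ permutes the left cosets of $K$.

Let $f\in\Gamma$, let $p\in\G$ project into $K$, and put $\psi=f\tau_pf^{-1}$. We shall prove that $D\bar\psi=I$. Then $\psi$ is affine by Lemma~\ref{lift}, and being sublinear it is a translation. So $p\in L$, which contradicts $K\ne\{0\}$.

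A sufficient condition is that there be linear maps $A_x\colon W\to W$ with
\begin{equation}\label{affinecosets}
\bar f^1(xk)=\bar f^1(x)+A_xk^1\qquad(x\in\bar\G,\ k\in K).
\end{equation}
By continuity, it is enough to have this on almost every coset. To see that it suffices, note that $d(xk,k)=o(d(0,k))$, so $A_x=A$ does not depend on $x$. Extend $A$ linearly to $\bar V_1$. The Lipschitz function $\bar f^1(x)-Ax^1$ is right $K$-invariant. By Lemma~\ref{ideal}, it is invariant under the normal closure of $K$. Hence $D\bar f(\bar px)=D\bar f(x)$, that is, $D\bar\psi=I$.

\emph{Case 1: $[\bar V_1,W]\not\subset[W,W]$.} Choose a complement $U$ of $W$ in $\bar V_1$, and write $x^1=x_W+x_U$. Let $\theta\in\bar V_2^*$ vanish on $[W,W]$, and put $P(x)=\theta(x^2-\frac12[x_U,x_W])$. For $X\in\bar V_1$ we have $Xx^2=\frac12[x^1,X]$, so
\[
XP=\theta[x_W,X_U]+\tfrac12\theta[x_U,X_U].
\]
Thus $P$ is right $K$-invariant, and so are $P\circ\bar f$ and $\bar f_U$. By the chain rule,
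\[
X(P\circ\bar f)=\theta[\bar f_W,X\bar f_U]+\tfrac12\theta[\bar f_U,X\bar f_U].
\]
For $w_i\in W$ we have $w_1\cdots w_sX(P\circ\bar f)=[w_1,[\dots,[w_s,X]]](P\circ\bar f)=0$. So the left hand side is a polynomial on almost every coset. By Lemma~\ref{ideal}, the vectors $X\bar f_U$ are constant on almost every coset, and they span $U$.

Hence $\theta[\bar f_W,u]$ is a polynomial on almost every coset, for all such $\theta$ and all $u\in U$. The common kernel of the functionals $\theta[\cdot,u]$ on $W$ is $\{w:[w,\bar V_1]\subset[W,W]\}$. It is invariant and proper, hence zero. So $\bar f_W$ is a Lipschitz polynomial on almost every coset, which gives \eqref{affinecosets}.

In the remaining cases $[\bar V_1,W]\subset[W,W]$. Then $\kk$ is an ideal, and it is nonabelian by Lemma~\ref{flow}.

\emph{Case 2: $\dim\kk\ge4$.} The maps $k\mapsto\bar f(x)^{-1}\bar f(xk)$ are bi-Lipschitz homeomorphisms of $K$. For almost every $x$, their differentials are restrictions of $D\bar f$. By tameness, either Theorem~\ref{conformal} or Proposition~\ref{irreducible} applies to them. So they are affine, and \eqref{affinecosets} holds.

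\emph{Case 3: $\kk$ is the three dimensional Heisenberg algebra.} The centralizer $W^\perp$ of $W$ in $\bar V_1$ is an invariant complement of $W$. Let $A_1\subset\Aut(\g)$ be the subgroup that acts trivially on $\lf$ and on $W^\perp$. Let $A_2\subset A_1$ consist of the elements with determinant one on $W$. Both are algebraic and normal in $\Aut(\g)$. Since $K$ is normal, $\bar\psi$ maps each coset of $K$ to itself. Together with \eqref{core}, this shows that $D\psi\in A_1$ almost everywhere.

We claim that $A_2$ acts trivially on $W$. Otherwise its image is not unipotent, because its fixed line would be invariant. By the Jordan decomposition, $A_2$ then contains a semisimple element $h$ with eigenvalues $a^{\pm1}\ne1$ on $W$. Let $U\subset V_1$ be the preimage of $W^\perp$. Then $h$ is the identity on $U$, and $V_1\otimes\C$ is spanned by $U$ and two eigenvectors $X,X'$ with eigenvalues $a,a^{-1}$.

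The brackets $[X,\lf]$, $[X,U]$ and $[X,[X,X']]$ lie both in $\lf\otimes\C$ and in the $a$-eigenspace of $h$. So they vanish. But $\g\otimes\C$ is spanned by $\lf$, the subalgebra generated by $U$, and $X,X',[X,X']$. Thus $\ad X$ has rank one, contrary to Theorem~\ref{rankone}. This proves the claim.

Commutators of $A_1$ with $\Aut(\g)$ lie in $A_2$. So on $W$ the group $A_1$ commutes with an irreducible group. By Schur's lemma it acts by real or complex scalars, hence by similarities. As in Case 2, Theorem~\ref{conformal} shows that $\bar\psi$ satisfies \eqref{affinecosets}. Sublinearity forces $A_x=I$. Thus $D\bar\psi$ is the identity on $W$ as well as on $W^\perp$. This completes the proof of Theorem~\ref{liouville}, and with it that of Theorems~\ref{smooth} and~\ref{flat}. \qed

\end{document}
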